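\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Lau}[1]{(\!(#1)\!)}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Inn}{Inn}

\title[Unitary duals of contraction groups]{The type I and CCR properties for locally compact contraction groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22D10, 22D25, 22D05, 20G25}
\keywords{Unitary representation, type I group, CCR group, scale group, contraction group, unipotent linear algebraic group}

\begin{document}

\begin{abstract}
For an arbitrary locally compact contraction group $(N,\alpha)$, we describe the unitary dual of $N\rtimes_\alpha\Z$ in terms of that of $N$. We show that $N\rtimes_\alpha\Z$ is type I if and only if $N$ is, and that $N$ is then nilpotent. This removes the CCR hypothesis from a theorem of Carter. That hypothesis is strictly stronger than type I: we construct torsion contraction groups that are type I but not CCR. In particular, the primitive ideal space of a nilpotent locally compact group need not be $T_1$. We also prove that every unipotent linear algebraic group over a local field of positive characteristic is CCR.
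\end{abstract}
\maketitle

\section{Introduction}

Two properties govern how much can be said about the unitary dual $\widehat G$ of a second countable locally compact group $G$. The group is \emph{type I} when all of its factor representations are multiples of irreducible ones, and \emph{CCR} when $C^*(G)$ acts by compact operators in each irreducible representation. By Glimm's work, these say that $\widehat G$ is respectively $T_0$ and $T_1$; see \cite{Dix77,BH20}. Both properties are well understood for connected Lie groups and for discrete groups, and much less so for totally disconnected groups.

A \emph{locally compact contraction group} is a locally compact group $N$ together with an automorphism $\alpha$ whose positive powers converge pointwise to the identity element. When $N$ is totally disconnected and non-trivial, $N\rtimes_\alpha\Z$ is a closed vertex-transitive group of automorphisms of a regular tree fixing an end \cite{BW04}. Carter \cite{Car24} calls these groups \emph{contractive scale groups}. He began the study of their unitary representations and raised the following problem.

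\begin{prob}\label{prob}
For which locally compact contraction groups is $N$, or $G=N\rtimes_\alpha\Z$, a type I group or a CCR group?
\end{prob}

His main result \cite[Theorem 1.2]{Car24} says that $G$ is not CCR if $N$ is non-trivial, and that, \emph{if $N$ is CCR}, then $G$ is type I and $\widehat G$ consists of $\widehat\Z$ and of representations induced from $N$. The hypothesis is used to control the orbits of $\Z$ on $\widehat N$. It holds for torsion-free groups, but fails for uncountably many torsion groups \cite{CC25}. Our first theorem needs no hypothesis on $N$.

\begin{thm}\label{thm:A}
Let $(N,\alpha)$ be any locally compact contraction group and $G:=N\rtimes_\alpha\Z$. The following hold:
\begin{enumerate}[(i)]
\item $\Z$ acts freely on $\widehat N\smallsetminus\{1\}$, and $\pi\mapsto\ind_N^G\pi$ induces a bijection
\[(\widehat N\smallsetminus\{1\})/\Z\longrightarrow\widehat G\smallsetminus\widehat\Z;\]
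\item $G$ is type I if and only if $N$ is type I;
\item If $N$ is type I, then $N$ is nilpotent.
\end{enumerate}
\end{thm}

Problem \ref{prob} is thereby reduced to nilpotent torsion groups. The most natural of these are unipotent linear algebraic groups over local fields of positive characteristic. Whether all unipotent groups over such fields are type I, or CCR, is asked in \cite[\S5]{Boy11}, \cite[Remark 1(iv)]{BE21} and \cite[\S5.2]{Car24}, and the question is recorded as open in \cite{CC25}. Boyarchenko \cite{Boy11} settled the case of the groups $1+A$, with $A$ a nilpotent associative algebra. Caprace and Carter \cite{CC25} settled the case of central extensions of vector groups with bilinear commutator map. The orbit method of \cite{How77,EK12} requires the nilpotency class to be less than the characteristic, together with a regularity condition. We answer the question in full.

\begin{thm}\label{thm:B}
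Let $\mathbf U$ be a unipotent linear algebraic group over a local field $k$ of positive characteristic. Then $\mathbf U(k)$ is CCR.
\end{thm}

One would next like to know whether type I and CCR are equivalent for $N$. They are for nilpotent groups of class two, whose primitive ideal space is $T_1$ by a theorem of Poguntke. The $T_1$ property is also known for nilpotent groups with a compactly generated open normal subgroup, by work of Carey--Moran and Ludwig. Its validity for all nilpotent locally compact groups is stated as an open problem in \cite[\S2.1]{CC25}, where references for these results can be found. Both questions have a negative answer.

\begin{thm}\label{thm:C}
For every prime $p$ there is a locally compact contraction group $N$ of $p$-power exponent which is type I but not CCR. In particular, $N$ is a second countable nilpotent locally compact group whose primitive ideal space is not $T_1$.
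\end{thm}

Thus Theorem \ref{thm:A}(ii) produces type I scale groups to which Carter's theorem does not apply. We do not obtain an intrinsic criterion for a general nilpotent torsion contraction group to be type I; in class two, such a criterion is given in \cite{CC25}.

Theorem \ref{thm:A} rests on the existence of compact normal subgroups in torsion contraction groups, which we deduce from the structure theory of Gl\"ockner and Willis. Theorem \ref{thm:B} is proved by a Kirillov-style induction using the Mackey little group method. The difficulty is to show that the little groups are algebraic, and we do this by counting elements in finite subgroups. Theorem \ref{thm:C} comes from conjugation twisted by a non-algebraic embedding of local fields, and its proof uses Theorem \ref{thm:B}.

\section{Preliminaries}

Locally compact groups are second countable throughout, which is automatic for contraction groups. Representations are unitary, and \emph{bounded} means relatively compact.

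\subsection{Contraction groups}
Let $(N,\alpha)$ be a locally compact contraction group. A subgroup $M$ is \emph{stable} if it is closed and $\alpha(M)=M$. We use the following results. For (C1)--(C4) see \cite{GW10,GW21}, and for (C5) see \cite{GW21b}.
\begin{enumerate}
\item[(C1)] $\alpha^n\to1$ uniformly on compact sets. If $N$ is totally disconnected, then every compact set lies in a compact open subgroup $U$ with $\alpha(U)\subseteq U$.
\item[(C2)] $N$ is the direct product of a stable torsion-free nilpotent subgroup and the stable subgroup $\tor(N)$, which is totally disconnected and of finite exponent.
\item[(C3)] $N$ has a composition series of stable subgroups, and its length bounds that of every strictly increasing subnormal series of stable subgroups. If $N$ is torsion, then each composition factor is a restricted product $\bigoplus_{n<0}F\times\prod_{n\ge0}F$ with $F$ a finite simple group.
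\item[(C4)] If $N$ is abelian of prime exponent $p$, then $N\cong\F_p\Lau t^d$, with $\alpha$ acting as multiplication by $t$.
\item[(C5)] If $N$ has $p$-power exponent, then $N$ is nilpotent.
\end{enumerate}
If $N$ is totally disconnected, then $\Inn(x)\circ\alpha^n$ is contractive for all $x\in N$ and $n>0$. Indeed, it is conjugate to $\alpha^n$ by $\Inn(y)$, where $y=x\,\alpha^n(x)\,\alpha^{2n}(x)\cdots$. If $N$ is abelian, then $\chi\mapsto\chi\circ\alpha$ is contractive on $\widehat N$, by (C1).

\subsection{The Mackey little group method and crossed products}
A representation of a totally disconnected locally compact group is \emph{admissible} if every compact open subgroup has a finite-dimensional space of fixed vectors. Such a group is CCR exactly when its irreducible representations are admissible.

\begin{prop}[\cite{Mac76,Goo73,Wil81}]\label{prop:mackey}
Let $L$ be a nilpotent locally compact group.
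\begin{enumerate}[(i)]
\item Let $A$ be a closed abelian normal subgroup, and $Y\subseteq\widehat A$ a closed invariant set in which all orbits are closed. Let $\pi\in\widehat L$ be such that $\pi|_A$ has spectrum in $Y$. Then, for some $\xi\in Y$, $\pi$ is induced from an irreducible representation of the stabiliser $L_\xi$ in which $A$ acts by $\xi$.
\item Let $L$ act continuously on a second countable locally compact Hausdorff space $Y$. If all orbits are locally closed and all stabilisers are type I, then $C_0(Y)\rtimes L$ is type I. If $C_0(Y)\rtimes L$ is CCR, then all orbits are closed.
\end{enumerate}
\end{prop}

The next lemma is standard.

\begin{lem}\label{lem:cocompact}
A nilpotent locally compact group $L$ with a closed cocompact CCR subgroup $L'$ is CCR.
\end{lem}
\begin{proof}
By amenability, $C^*(L)$ embeds in $C(L/L')\rtimes L$. This algebra is Morita equivalent to $C^*(L')$ by Green's imprimitivity theorem \cite{Wil07}. The CCR property is Morita invariant and passes to C$^*$-subalgebras.
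\end{proof}

\subsection{Unipotent groups}
Let $K$ be a local field of characteristic $p$. A smooth connected unipotent $K$-group is \emph{split} if it is an iterated extension of copies of $\mathbb G_a$. It is then an affine space as a variety, and its torsors over affine schemes are trivial. We also need the following.
\begin{enumerate}
\item[(U1)] A smooth connected unipotent $K$-group $\mathbf H$ has a split normal $K$-subgroup $\mathbf H_s$ such that $(\mathbf H/\mathbf H_s)(K)$ is compact \cite[Theorem B.3.4]{CGP15}, \cite[VI.1]{Oes84}.
\item[(U2)] In a smooth commutative affine $K$-group killed by $p$, every vector subgroup is a direct factor. If such a group is split, then it is a vector group \cite[Corollary B.1.12]{CGP15}.
\item[(U3)] A homomorphism of linear algebraic $K$-groups has closed image on $K$-points. Indeed, the image is a subgroup, and orbits of algebraic actions on $K$-points are locally closed \cite[\S6 and Appendix]{BZ76}.
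\end{enumerate}

\section{General contraction groups}

In this section we prove Theorem \ref{thm:A}. We begin with the group theory.

\subsection{Compact normal subgroups and finite quotients}

\begin{lem}\label{lem:minimal}
Let $(N,\alpha)$ be a torsion contraction group and $M$ a minimal non-trivial stable normal subgroup. Then one of the following holds:
\begin{enumerate}[(a)]
\item $N$ has a finite normal subgroup containing a non-abelian simple group;
\item $M$ is abelian of prime exponent $p$, and $\bar N:=N/C_N(M)$ has no non-trivial normal $p$-subgroup.
\end{enumerate}
\end{lem}
\begin{proof}
By (C3), $M$ has a finite simple subnormal subgroup $F$.

Suppose that $F$ is non-abelian, and let $\Omega$ be the set of its conjugates under $N\rtimes_\alpha\Z$. Distinct members of $\Omega$ commute, by a theorem of Wielandt \cite[13.3.1]{Rob96}. Any union of $\langle\alpha\rangle$-orbits in $\Omega$ topologically generates a stable subgroup. The remaining members of $\Omega$ centralise this subgroup, so they do not lie in it. By (C3), there are therefore only finitely many $\langle\alpha\rangle$-orbits. An $N$-orbit meets each of them at most once, since otherwise a contractive automorphism $\Inn(x)\circ\alpha^n$ would preserve a non-trivial finite group. So $F$ has finitely many $N$-conjugates, and their product gives (a).

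Suppose that $F$ has prime order $p$. The largest normal $p$-subgroup of $M$ contains $F$ and is characteristic. It is closed because the exponent is finite, so it equals $M$. By (C5), $M$ has a central element of order $p$, and by minimality $M$ is abelian of exponent $p$. Likewise, the largest normal $p$-subgroup $P$ of $\bar N$ is stable, and $M\rtimes P$ is nilpotent by (C5). So $P$ fixes a non-trivial element of $M$. By minimality it fixes all of $M$, whence $P=1$.
\end{proof}

In case (b) we write $M$ additively. Let $S\le\bar N$ be a compact subgroup of order prime to $p$. As $M$ has a basis of $S$-invariant open subgroups, averaging over $S$ defines a continuous projection $e_S$ of $M$ onto the fixed points of $S$.

\begin{lem}\label{lem:coprime}
Suppose in addition that $S\ne1$ and $\alpha(S)\subseteq S$. Then $f:=e_{\alpha(S)}-e_S$ is a non-zero idempotent with finite image, and $(1-e_S)M$ is compact and non-zero.
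\end{lem}
\begin{proof}
Put $e_n:=e_{\alpha^n(S)}$. Since $e_me_n=e_{\min(m,n)}$, the maps $f_n:=e_{n+1}-e_n=\alpha^nf\alpha^{-n}$ are pairwise orthogonal idempotents. Identify $M$ with $\F_p\Lau t^d$ as in (C4). Applying the $f_n$ to a linear relation shows that elements of $fM$ which are independent over $\F_p$ are independent over $\F_p\Lau t$. Hence $fM$ is finite. For $x\in M$ we have $e_nx\to x$ as $n\to\infty$, so $x-e_0x=\sum_{n\ge0}f_nx$. This lies in the $\F_p[[t]]$-span of $fM$, which is compact. Finally $e_0\ne1$, as $S$ acts faithfully, and so $f\neq0$.
\end{proof}

\begin{prop}\label{prop:structure}
Let $(N,\alpha)$ be a non-trivial torsion contraction group.
\begin{enumerate}[(i)]
\item $N$ has a compact normal subgroup $K\ne1$ with $\alpha(K)\subseteq K$.
\item If $N$ is not nilpotent, then it has a continuous homomorphism onto a finite group which is not nilpotent.
\end{enumerate}
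\end{prop}
\begin{proof}
(i) It suffices to find a compact normal subgroup $K\neq1$, since by (C1) the groups $\alpha^n(K)$, $n\ge0$, generate a bounded subgroup. We induct on the composition length. We may assume that we are in case (b) of Lemma \ref{lem:minimal} and that $M$ is not central. By induction, $\bar N$ has a compact normal subgroup $\bar K\ne1$ with $\alpha(\bar K)\subseteq\bar K$. It is not a $p$-group, so it has a Sylow $\ell$-subgroup $S\ne1$ for some prime $\ell\ne p$. By Sylow's theorem, we may assume that $\alpha(S)\subseteq S$ after composing $\alpha$ with an inner automorphism.

The group $W:=(1-e_S)M$ is then compact and non-zero, and it is invariant under the normaliser of $S$. The Frattini argument gives $\bar N=\bar K\,N_{\bar N}(S)$. So the compact set $\bar K\cdot W$ is $N$-invariant, and it topologically generates a compact normal subgroup.

(ii) By (C3), we may pass to a quotient and assume that $N/M$ is nilpotent, where $M$ is as in Lemma \ref{lem:minimal}. In case (a), take the action of $N$ on the finite normal subgroup by conjugation. In case (b), $\bar N$ is non-trivial and nilpotent, and has no element of order $p$. Choose a compact central subgroup $S\ne1$ of $\bar N$ with $\alpha(S)\subseteq S$. The idempotent $f$ of Lemma \ref{lem:coprime} commutes with $N$, and $e_Sf=0$. Hence $M/\ker f$ is a non-trivial finite normal subgroup of $N':=N/\ker f$ which meets the centre trivially. So $N'$ is finite-by-nilpotent but not nilpotent. By a theorem of P.~Hall \cite[14.5.3]{Rob96}, some term of its upper central series has finite index. This term is closed, and the quotient by it is not nilpotent.
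\end{proof}

\subsection{The unitary dual of the semi-direct product}
Let $W^*(N):=C^*(N)^{**}$, on which $\alpha$ acts. For a closed normal subgroup $M$, let $p_M\in W^*(N)$ be the central projection onto the $M$-fixed vectors.

\begin{lem}\label{lem:wandering}
For every locally compact contraction group $(N,\alpha)$, there is a central projection $z\in W^*(N)$ such that the projections $\alpha^n(z)$, $n\in\Z$, are pairwise orthogonal with sum $1-p_N$.
\end{lem}
\begin{proof}
Let $N\ne1$. It suffices to find a stable normal subgroup $M\ne1$ and a central projection $z'$ whose translates are orthogonal with sum $1-p_M$. Indeed, we can then add to $z'$ the projection in $p_MW^*(N)=W^*(N/M)$ given by induction on the composition length.

If $\tor(N)\ne1$, take $K\le\tor(N)$ as in Proposition \ref{prop:structure}(i). It is normal in $N$ by (C2). Let $M$ be the closure of $\bigcup_n\alpha^n(K)$. The projections $p_{\alpha^n(K)}$ increase to $1$ as $n\to\infty$ and decrease to $p_M$ as $n\to-\infty$. So we may take $z':=p_{\alpha(K)}-p_K$.

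Otherwise $N$ is nilpotent, and we let $M$ be its centre. The dual automorphism $\widehat\alpha$ of $\widehat M$ is contractive. Let $C\subseteq\widehat M$ be a compact identity neighbourhood and $D:=\bigcap_{n\ge0}\widehat\alpha^{-n}(C)$. By (C1), the translates of $D\smallsetminus\widehat\alpha(D)$ partition $\widehat M\smallsetminus\{1\}$. Let $z'$ be the spectral projection of this Borel set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\rho$ be a representation of $G$ without non-zero $N$-fixed vectors. The projections $\rho(\alpha^n(z))$ form a system of imprimitivity based on $G/N$. So $\rho\simeq\ind_N^G\pi$, where $\pi$ is the representation of $N$ on the range of $\rho(z)$. Conversely, if $\pi(z)=1$, then $\ind_N^G\pi$ has no non-zero $N$-fixed vectors, and the range of $z$ in it is the space of $\pi$. Intertwining operators commute with $z$. Hence, if $\pi(z)=1$ and $\pi'(z)=1$, restriction is an isomorphism
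\[\operatorname{Hom}(\ind_N^G\pi,\ind_N^G\pi')\cong\operatorname{Hom}(\pi,\pi').\]
The correspondence $\pi\leftrightarrow\rho$ therefore preserves equivalence, irreducibility, factoriality and type.

Every factor representation of $N$ on which $N$ acts non-trivially sends exactly one of the $\alpha^n(z)$ to $1$. Every factor representation of $G$ either factors through $\Z$ or has no non-zero $N$-fixed vectors. This proves (i) and (ii).

For (iii) we apply Thoma's theorem to a discrete quotient, as is done for restricted products in \cite[Proposition 5.8]{CKM23}. By (C2) we may assume that $N$ is torsion. Let $\phi:N\to F$ be a continuous homomorphism onto a finite group. By (C1), $x\mapsto(\phi(\alpha^nx))_{n\ge0}$ is a homomorphism $N\to\bigoplus_{n\ge0}F$ with open kernel. Its image is a discrete type I group, so by \cite{Tho68} it equals $TA$ for a finite set $T$ and an abelian subgroup $A$. For large $n$, the $n$-th coordinate is trivial on $T$, so it maps $A$ onto $F$. Thus $F$ is abelian, and $N$ is nilpotent by Proposition \ref{prop:structure}(ii).
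\end{proof}

\section{Unipotent linear algebraic groups over $\F_p\Lau t$}

In this section we prove Theorem \ref{thm:B}. By restriction of scalars we may assume that $k=\F_p\Lau t$ and that $\mathbf U(k)$ is a Zariski closed subgroup of the upper unitriangular group $U_d(k)$. The letter $q$ denotes a variable power of $p$, and $k_q:=\F_p\Lau{t^q}$ is the field of $q$-th powers.

We call a map \emph{polynomial} if it is polynomial in $k_q$-linear coordinates for some $q$, and hence for all larger $q$. A subgroup $H\le U_d(k)$ is \emph{$p$-algebraic} if it is the zero set of a polynomial map. For all large $q$ we then have $H=\mathbf H(k_q)$, where the Zariski closure $\mathbf H$ is a smooth unipotent $k_q$-group.

Let $H_s$ be the group of points of the split subgroup $\mathbf H_s\le\mathbf H^\circ$ given by (U1). It is normal and cocompact in $H$, and it is the image of a vector space under a polynomial map. Every polynomial map from a vector space to $H$ which takes the value $1$ has image in $H_s$, since $\mathbf H/\mathbf H_s$ is affine and bounded polynomials are constant. In particular, $H_s$ does not depend on $q$. We call $H$ \emph{split} if $H=H_s$.

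\subsection{Commutator pairings}
For $\phi:k\to k$ and $\lambda\in k$, put $T_\lambda\phi(x):=\phi(\lambda x)$. Call $\phi$ \emph{recurrent} if there is a non-zero $P\in\F_p[X,Y]$ with $P(T_\lambda,\lambda)\phi=0$ for all $\lambda\in k$. Recurrent functions form a $k$-vector space which is closed under $\phi\mapsto\phi^p$. This space contains all polynomial functions, because a homogeneous polynomial of degree $m$ over $k_q$ is killed by $T_\lambda^q-\lambda^{qm}$.

The next argument is in the spirit of the work of Borel and Tits on abstract homomorphisms \cite{BT73}.

\begin{lem}\label{lem:recurrent}
If $\phi:k\to k$ is continuous, additive and recurrent, then $x\mapsto\phi(x)^q$ is polynomial for some $q$.
\end{lem}
\begin{proof}
Taking $\lambda=t$ shows that the $k$-span $\mathcal V$ of the functions $T_t^i\phi$, $i\in\Z$, is finite-dimensional. It is therefore closed under pointwise limits. As $\phi$ is additive and continuous, $\mathcal V$ is invariant under every $T_\lambda$, and $\lambda\mapsto T_\lambda$ is a ring homomorphism $k\to\operatorname{End}_k(\mathcal V)$. Moreover $P(T_\lambda,\lambda)=0$ on $\mathcal V$.

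The joint eigenvalues on $\mathcal V\otimes\bar k$ are field embeddings $\tau:k\to\bar k$ with $P(\tau(\lambda),\lambda)=0$ for all $\lambda$. By Artin's theorem, algebraically dependent additive maps satisfy an additive polynomial relation \cite[VI, Theorem 12.1]{Lan02}. So there is a non-trivial identity $\sum_i a_i\tau(\lambda)^{p^i}+\sum_j b_j\lambda^{p^j}=0$. By linear independence of characters, $\tau(\lambda)^{p^i}=\lambda^{p^j}$ identically, for some $i$ and $j$.

For large $q$, the operator $T_{\lambda^q}=T_\lambda^q$ acts on each joint generalised eigenspace as the scalar $\tau(\lambda)^q$, which is a positive integral power of $\lambda$. Hence $\phi(\lambda^qx)$ is a polynomial in $\lambda$ for each $x$, and its coefficients lie in $k$ because its values do. Thus $\phi(\sum_{i=0}^{q-1}\lambda_i^qt^i)^q$ is a polynomial in the $k_q$-coordinates $\lambda_i^q$.
\end{proof}

Fix a non-trivial character $\psi$ of $k$.

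\begin{prop}\label{prop:pairing}
Let $\mathbf H$ be a split unipotent $k$-group and $H=\mathbf H(k)$. Let $Z$ be a closed normal subgroup of $H$ and $\chi$ an $H$-invariant continuous character of $Z$. Let $a:\mathbb A^1\to\mathbf H$ be a $k$-morphism which induces a homomorphism from $k$ into the centre of $H/Z$. Define a continuous homomorphism $B:H\to k$ by
\[\chi([h,a(y)])=\psi(B(h)y)\qquad(h\in H,\ y\in k).\]
Then $h\mapsto B(h)^q$ is polynomial for some $q$.
\end{prop}
\begin{proof}
We first show that $B\circ s$ is recurrent for every $k$-morphism $s:\mathbb A^1\to\mathbf H$. Embed $\mathbf H$ in $U_d$ and let $\lambda,x,y$ be indeterminates. Let $\Gamma_n\le U_d(k[\lambda,x,y])$ be generated by the elements $s(\lambda^ix)$ and $a(\lambda^jy)$ with $0\le i,j<n$. Each entry of an element of $\Gamma_n$ is an $\F_p$-linear combination of products of fewer than $d$ entries of generators. It therefore lies in the $\F_p$-span of the terms $c\lambda^ux^vy^w$, where $u=O(n)$ and $(c,v,w)$ ranges over a finite set independent of $n$. Hence $|\Gamma_n|\le p^{O(n)}$. For large $n$, two of the $p^{n^2}$ ordered products
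\[\prod_{0\le i,j<n}[s(\lambda^ix),a(\lambda^jy)]^{m_{ij}},\qquad 0\le m_{ij}<p,\]
must coincide. Specialise the indeterminates and apply $\chi$. This gives $c_{ij}\in\F_p$, not all zero, with $\psi\big(y\sum c_{ij}\lambda^jB(s(\lambda^ix))\big)=1$ for all $\lambda,x,y\in k$. So $B\circ s$ is recurrent.

We now prove the assertion for the restriction of $B$ to each split $k$-subgroup $\mathbf H'$, by induction on its dimension. Choose a split normal subgroup $\mathbf H''$ of $\mathbf H'$ with quotient $\mathbb G_a$, and a section $s:\mathbb A^1\to\mathbf H'$ with $s(0)=1$. Choose $q$ such that $B^q$ is polynomial on $\mathbf H''(k)$, and put $\phi:=(B\circ s)^q$. Then
\[\omega(x,x'):=\phi(x)+\phi(x')-\phi(x+x')=B\big(s(x)s(x')s(x+x')^{-1}\big)^q\]
is polynomial. So the law $(w,x)(w',x')=(w+w'+\omega(x,x'),x+x')$ makes $k\times k$ the group of points of a smooth group over some $k_{q'}$. This group is commutative and killed by $p$, because $(w,x)\mapsto(w+\phi(x),x)$ is an isomorphism of abstract groups onto $k^2$.

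By (U2), there is a homomorphism of the form $(w,x)\mapsto w+\phi_0(x)$ with $\phi_0$ polynomial. Then $\phi-\phi_0$ is continuous, additive and recurrent. By Lemma \ref{lem:recurrent}, $(B\circ s)^{q''}$ is polynomial for some $q''$. Since $(h,x)\mapsto hs(x)$ is an isomorphism of varieties $\mathbf H''\times\mathbb A^1\to\mathbf H'$, the induction is complete.
\end{proof}

\subsection{Admissibility of irreducible representations}
Let $U^{(j)}\le U_d(k)$ consist of the matrices whose first $j-1$ superdiagonals vanish. For a $p$-algebraic group $H$, put $H^j:=(H\cap U^{(j)})_s$. This is a normal subgroup of $H$, and $H^d=1$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We prove the following statement by induction on $j$, for all $d$ at once.
\begin{quote}
$(*_j)$ If $H\le U_d(k)$ is $p$-algebraic, then every irreducible representation $\pi$ of $H$ in which $H^j$ acts by scalars is admissible.
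\end{quote}
It suffices to prove $(*_j)$ for split groups. Indeed, let $D$ be the kernel of $\pi|_{H^j}$. Then $(H_s)^j=H^j$ is central modulo $D$, so $H_s/D$ is CCR by the split case. Hence $H/D$ is CCR by Lemma \ref{lem:cocompact}. In particular, $(*_1)$ holds.

Assume $(*_j)$. Let $H$ be split, put $A:=H^j$ and $Z:=H^{j+1}$, and suppose that $Z$ acts in $\pi$ by a character $\chi$. The polynomial maps $(h,a)\mapsto[h,a]$ and $a\mapsto a^p$, on $H\times A$ and on $A$, take values in $H\cap U^{(j+1)}$ and hence in $Z$. For a split group $L$ with $Z\le L\le A$, we obtain a homomorphism
\[\beta_L:H\to\widehat{L/Z},\qquad h\mapsto\chi([h,\,\cdot\,]).\]
By (U2), $L/Z$ is a vector group over some $k_q$, and its coordinate axes lift to morphisms into $L$. Apply Proposition \ref{prop:pairing} to these lifts, with $k_q$ as the ground field. It shows that $\beta_L$ becomes polynomial after its coordinates are raised to some power of $p$. This operation is a closed embedding of topological groups. So $\ker\beta_L$ is $p$-algebraic, and $\beta_L(H)$ is closed by (U3).

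To obtain a suitable abelian normal subgroup we double $A$. Put $R:=A\cap\ker\beta_A$, and choose an irreducible representation $\tau$ of $A$ in which $Z$ acts by $\bar\chi$. Consider the block diagonal group $H':=H\times A\le U_{2d}(k)$ and its irreducible representation $\pi':=\pi\times\tau$. It suffices to show that $\pi'$ is admissible. We have $(H')^j=A\times A$, and $(H')^{j+1}=Z\times Z$ acts by $\chi':=\chi\times\bar\chi$. The previous paragraph applies to $H'$ and its split subgroup
\[L:=\{(ar,a):a\in A,\ r\in R_s\}.\]
Let $H_1\le H'$ be the kernel of $\beta_L$. For $a_1,a_2\in A$ we have
\[\chi'([(a_1,a_2),(ar,a)])=\chi([a_2^{-1}a_1,a]).\]
So $H_1\cap(A\times A)=\{(ar,a):a\in A,\ r\in R\}$. It follows that $L/\ker\chi'$ is abelian and that $H_1^j=L$.

The group $H'$ acts on the characters of $L$ extending $\chi'$ through translations by the closed group $\beta_L(H')$, and every stabiliser is $H_1$. By Proposition \ref{prop:mackey}(i), $\pi'\simeq\ind_{H_1}^{H'}\pi_1$, where $\pi_1$ is irreducible and $L$ acts in it by a character $\xi$. By $(*_j)$, $\pi_1$ is admissible.

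Let $C\le H'$ be a compact open subgroup. The space of $C$-fixed vectors in $\pi'$ is the sum, over the double cosets $CgH_1$, of the spaces of $(g^{-1}Cg\cap H_1)$-fixed vectors in $\pi_1$. Each summand is finite-dimensional, and it vanishes unless the character $l\mapsto\xi(g^{-1}lg)$ is trivial on $C\cap L$. The characters of $L/\ker\chi'$ with this property form a compact set. Also, $H'/H_1$ maps homeomorphically onto the closed orbit of $\xi$. So only finitely many double cosets contribute, which proves $(*_{j+1})$.
\end{proof}

\section{Type I contraction groups that are not CCR}

In this section we prove Theorem \ref{thm:C}. For a sequence $x=(x_j)_{j\ge0}$ in $\F_p$, put $x_{-1}:=0$ and
\[f_j(x):=x_j(x_j-x_{j-1}).\]
The construction exploits two features of these quadratic forms. First, the sequences $(1,\dots,1,0,0,\dots)$ all give the same values of the $f_j$; this will produce an orbit that is not closed. Second, a sequence with $f_j(x)=0$ for all large $j$ cannot be altered at finitely many distant places without changing some $f_j$; this will make all orbits locally closed.

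\subsection{A twisted conjugation action}
Let $k=\F_p\Lau t$, with valuation $\nu$, absolute value $|\cdot|$ and valuation ring $\mathcal O$. From now on we fix
\[q:=p^7,\qquad Q:=p^4q^2,\qquad\xi:=t^{-p^2},\qquad\xi_j:=\xi^{q^j},\qquad t_j:=t^{q^j}.\]
Let $\sigma:\F_p\Lau{\xi^{-1}}\to k$ be the isometric field embedding with $\sigma(\xi)=\xi+t$. Put $\delta c:=\sigma(c)-c$, so that $\delta\xi_j=t_j$. Finally, let $\varpi:=\xi^{1-q}$, $K:=\F_p\Lau\varpi$ and $E_n:=\xi^nK$. The space $E_n$ depends only on $n$ modulo $q-1$.

If $n=p^vn'$ with $p\nmid n'$, then the binomial theorem gives
\begin{equation}\label{eq:mu}
\mu(n):=\nu(\delta\xi^n)=-p^2n+(p^2+1)p^v=p^v\big(1-p^2(n'-1)\big).
\end{equation}
Since $\mu(n)$ has the same $p$-adic valuation as $n$, the map $\mu$ is injective. Hence $\nu(\delta c)$ is the least value of $\mu$ on the non-zero exponents of $\xi$ occurring in $c$. (Computations of this kind go back to Sen \cite{Sen69}.)

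\begin{lem}\label{lem:delta}
The following hold:
\begin{enumerate}[(i)]
\item If $\delta c\ne0$, then $\nu(\delta c)=p^vm$ with $v\ge0$ and $m\equiv1\pmod{p^2}$;
\item If $c$ lies in $E_{1+p}$, $E_{1+Q}$ or $E_{1+p+Q}$, then $|c|\le\max(1,|\delta c|^3)$;
\item The closure of $\delta E_1$ is $\delta E_1+\{\sum_{j\ge0}x_jt_j:x_j\in\F_p\}$;
\item If $h_n\in E_1$ and $\delta h_n\to0$, then $h_n=h_n'+h_n''$, where $h_n'\to0$ and $h_n''$ is a finite $\F_p$-linear combination of elements $\xi_j$ whose indices tend to infinity with $n$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from \eqref{eq:mu}. If $n>0$ is not a power of $p$, then $n'\ge2$ and so $\mu(n)\le-p^2n/3$. No power of $p$ is an exponent in the three spaces in (ii), which proves (ii). The exponents in $E_1$ are of three kinds. The negative ones span a compact group and have $\mu>0$. The powers of $q$ have $\mu(q^j)=q^j$. The other positive ones have $\mu<0$, so $\delta$ maps their span onto a discrete subgroup. Parts (iii) and (iv) follow.
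\end{proof}

For $y\in k$ put $y^*:=y^p-y^{pq}$. Let $\bar H\le U_4(k)$ be the group of all matrices
\[g=\begin{pmatrix}1&h^Q&g_{13}&g_{14}\\&1&h&g_{24}\\&&1&h^*\\&&&1\end{pmatrix},\qquad
\begin{aligned}&h\in E_1,&&g_{13}\in E_{1+Q},\\&g_{24}\in E_{1+p},&&g_{14}\in E_{1+p+Q}.\end{aligned}\]
It acts on $U_4(k)$ by $S\mapsto\sigma(g)Sg^{-1}$, where $\sigma$ is applied entrywise.

\begin{lem}\label{lem:notproper}
There is an unbounded sequence $g_n\in\bar H$ such that $\sigma(g_n)g_n^{-1}$ is bounded.
\end{lem}
\begin{proof}
Take $h=\xi_0+\dots+\xi_n$, so that $h^*=\xi_0^p-\xi_{n+1}^p$. To each monomial $\pm\xi^{p^i}$ of $h^Q$, $h$ or $h^*$ attach the matrix $1\pm\xi^{p^i}e$, where $e$ is the matrix unit $e_{12}$, $e_{23}$ or $e_{34}$ respectively. Let $g_n\in\bar H$ be the product of these matrices, with $i$ increasing from left to right. The values of $i$ which occur differ by at least $3$, except for the first two, which are $0$ and $1$.

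Appending the factor $1\pm\xi^{p^i}e$ to a partial product $g$ changes $\sigma(g)g^{-1}$ by $\pm t^{p^i}\sigma(g)eg^{-1}$. The entries of $\sigma(g)eg^{-1}$ have degree at most two in the earlier monomials and their images under $\sigma$. From the third factor on, they are therefore bounded by $|\xi|^{2p^{i-3}}\le|t|^{-p^i}$, and the change has entries in $\mathcal O$.
\end{proof}

\begin{prop}\label{prop:nonrecurrent}
Let $S\in U_4(k)$ satisfy $S_{34}=S_{23}^*$. If $g_n\in\bar H$ and $\sigma(g_n)Sg_n^{-1}\to S$, then the entries $h_n:=(g_n)_{23}$ are bounded.
\end{prop}
\begin{proof}
Suppose, after passing to a subsequence, that $|h_n|\to\infty$. We have $\delta h_n\to0$. Multiplying $g_n$ on the left by elements tending to $1$, we may assume by Lemma \ref{lem:delta}(iv) that
\[h_n=\sum_{j=l}^m a_j\xi_j,\qquad a_j\in\F_p,\quad a_la_m\ne0,\quad l\to\infty.\]
Here $l$, $m$ and the $a_j$ depend on $n$. We drop the index $n$, and write $S':=\sigma(g)Sg^{-1}$ and $\zeta:=h^Q$. Implied constants are independent of $n$. We are free to replace $S$ by another point of its orbit, since conjugating $g$ does not change $h$.

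A tilde will denote the lower right $3\times3$ block of a matrix, and we put $r:=(\zeta,g_{13},g_{14})$. The $(2,4)$ entry of $\sigma(g)S=S'g$ gives $\delta g_{24}=O(|h|^{pq})$. So $\tilde g=O(|h|^{3pq})$ by Lemma \ref{lem:delta}(ii). The first row of the same equation then gives
\begin{equation}\label{eq:row}
\sigma(r)\tilde S-r=O(|h|^{3pq})=O(|\zeta|^{1/12}).
\end{equation}

\emph{Step 1: we may assume that $S_{23}=\sum_{j\ge0}x_jt_j$ with $x_j\in\F_p$.} By Lemma \ref{lem:delta}(iii), it suffices to show that $S_{23}$ lies in the closure of $\delta E_1$. If it does not, we may assume that $S_{23}$ has maximal valuation in $S_{23}+\delta E_1$. By \eqref{eq:row}, $\delta g_{13}+\sigma(\zeta)S_{23}=o(|\zeta|)$. So for large $n$ there is $i\equiv1+Q\pmod{q-1}$ with
\[\mu(i)=\nu(S_{23})-p^2Qq^m.\]
Lemma \ref{lem:delta}(i) shows that $\nu(S_{23})\ne0$. For large $m$, the integers $\nu(S_{23})$, $i$ and $i':=i-Qq^m$ thus have the same $p$-adic valuation. Hence $\mu(i')=\nu(S_{23})$ by \eqref{eq:mu}. As $\xi^{i'}\in E_1$, subtracting a multiple of $\delta\xi^{i'}$ from $S_{23}$ contradicts maximality.

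\emph{Step 2: a normal form.} Put $b_j:=x_j-x_{j-1}$, so that $S_{34}=\sum_j b_jt_j^p$. Let $m':=m+2$, so that $\nu(\zeta)=-p^6q^{m'}$. Let $G_x\in U_3(k)$ have superdiagonal entries $A,B$ and corner entry $C$, where
\[A:=\sum_{j\le m'}x_j\xi_j,\qquad B:=\sum_{j\le m'}b_j\xi_j^p,\qquad C:=\sum_{i\le j\le m'}x_ib_j\xi_i\xi_j^p.\]
These lie in $E_1$, $E_p$ and $E_{1+p}$ respectively, and have absolute value at most $|\zeta|^{1/4}$. The matrix $T:=\sigma(G_x)^{-1}\tilde SG_x$, indexed by $2,3,4$, has entries
\[T_{23}=\sum_{j>m'}x_jt_j,\qquad T_{34}=\sum_{j>m'}b_jt_j^p,\qquad T_{24}=S_{24}+S_{23}B-\sigma(A)T_{34}-\delta C.\]
Now $\delta(\xi_i\xi_j^p)=t_i\xi_j^p+\xi_it_j^p+t_it_j^p$. Also $t_i\xi_j^p\in\mathcal O$ for $i>j$, and $\xi_it_j^p\in\mathcal O$ for $i<j$. With $\eta_j:=\xi_jt_j^p$, it follows that
\begin{equation}\label{eq:corner}
T_{24}\equiv S_{24}-\sum_{j\le m'}f_j(x)\eta_j\pmod{\mathcal O},\qquad\nu(\eta_j)=pq^j(1-p).
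\end{equation}

\emph{Step 3: $x$ is eventually constant.} Write $rG_x=(\zeta,r_3,r_4)$, so that $r_3\in E_{1+Q}$ and $r_4\in E_{1+p+Q}$. Multiplying \eqref{eq:row} by $G_x$ gives
\[\sigma(rG_x)T-rG_x=O(|\zeta|^{1/3}).\]
As $\zeta T_{23}\in\mathcal O$, the middle entry gives $\delta r_3=O(|\zeta|^{1/3})$, and so $r_3=O(|\zeta|)$. The last entry and \eqref{eq:corner} then give
\[\delta r_4=\sigma(\zeta)\sum_{j\le m'}f_j(x)\eta_j+O(|\zeta|).\]
Suppose that infinitely many $f_j(x)$ are non-zero, and let $j$ be the largest such index with $j\le m'$. For large $n$ we get $\nu(\delta r_4)=pq^j(1-p-p^5q^{m'-j})$, contrary to Lemma \ref{lem:delta}(i). So $x_j\in\{0,x_{j-1}\}$ for all large $j$, and $x$ has an eventual value $x_\infty$.

\emph{Step 4: the contradiction.} Let $x'$ be obtained from $x$ by adding $a_j$ to $x_j$ for $l\le j\le m$. Then $S'_{23}=\sum_j x'_jt_j$ and $S'_{34}=(S'_{23})^*$, so Step 2 applies to $S'$ and gives a matrix $T'$. The matrix $G_{x'}^{-1}\tilde gG_x$ has zero superdiagonal. If $c$ is its corner entry, then
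\[\delta c=T'_{24}-T_{24}=\sum_{j=l}^{m+1}\big(f_j(x)-f_j(x')\big)\eta_j+O(1).\]
Since $l\to\infty$, Lemma \ref{lem:delta}(i) and \eqref{eq:corner} force $f_j(x')=f_j(x)=0$ for $l\le j\le m+1$, once $n$ is large. But $f_l(x')=a_l^2\neq0$ if $x_\infty=0$, and $f_{m+1}(x')=-x_\infty a_m\ne0$ otherwise.
\end{proof}

\subsection{Construction of the group}
The map $h\mapsto h^*$ is not homogeneous, so we separate its two terms in order to obtain a contractive automorphism. We also add entries which will enforce the hypothesis of Proposition \ref{prop:nonrecurrent}. Let $\fa$ be the associative $k$-algebra with basis $e_{ij}$, where
\[ij\in\{12,\,23,\,34,\,35,\,63,\,73;\ \ 13,\,24,\,25,\,64,\,75;\ \ 14,\,15\}.\]
The product is that of $7\times7$ matrix units, with $e_{65}$ and $e_{74}$ set to zero. We call the first six pairs \emph{arrows}. The next five are paths of length two. Let $H\le1+\fa$ be the group of all $g$ such that
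\begin{gather*}
h:=g_{23}\in E_1,\qquad g_{12}=h^Q,\qquad g_{13}\in E_{1+Q},\\
g_{24},g_{25}\in E_{1+p},\qquad g_{14},g_{15}\in E_{1+p+Q},\\
(g_{63},g_{34},g_{64})=(g_{12}^p,g_{23}^p,g_{13}^p),\qquad(g_{73},g_{35},g_{75})=(g_{12}^{pq},g_{23}^{pq},g_{13}^{pq}).
\end{gather*}
Define a homomorphism $1+\fa\to U_4(k)$, $P\mapsto\bar P$, by keeping the entries $12,13,23$ and putting $\bar P_{i4}:=P_{i4}-P_{i5}$ for $i\le3$. It maps $H$ onto $\bar H$. The span $J$ of $e_{14},e_{15},e_{24},e_{25}$ is an ideal with $J\fa=0$. So is the span $J_0$ of $e_{14}+e_{15}$ and $e_{24}+e_{25}$. Put
\begin{gather*}
L:=\{(v,g,u):v\in\fa,\ g\in H,\ u\in g+J\},\\
(v,g,u)(v',g',u'):=(v+gv',gg',uu').
\end{gather*}
As $k$ is finite over $K$, this is the group of points of a unipotent $K$-group. It acts by affine maps on $X:=(1+\fa)\times(1+ke_{14}+ke_{24})\times\fa\times\fa$, whose second factor lies in $U_4(k)$, by
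\begin{equation}\label{eq:affine}
\begin{split}
(v,g,u)&\cdot(P,R,w_1,w_2)\\
&:=\big(\sigma(g)Pu^{-1},\ \bar gR\bar u^{-1},\ gw_1+v+g-1,\ gw_2+v+g-1\big).
\end{split}
\end{equation}
Taking $(1,1,0,0)$ as the origin identifies $X$ with $V_0:=\fa\oplus k^2\oplus\fa\oplus\fa$. The action of $\gamma=(v,g,u)$ becomes $w\mapsto\gamma w+c(\gamma)$, where $c:L\to V_0$ is a continuous cocycle and the linear part is
\[\gamma(P,b,w_1,w_2)=(\sigma(g)Pu^{-1},\ \bar gb,\ gw_1,\ gw_2).\]

Choose a diagonal matrix $D$ of powers of $\varpi$ such that $D_i/D_j$ equals $\varpi^Q$, $\varpi$, $\varpi^p$, $\varpi^{pq}$, $\varpi^{pQ}$, $\varpi^{pqQ}$ on the six arrows, in the order listed. Conjugation by $D$ is a contractive automorphism $\theta$ of $\fa$ which preserves $H$ and $J$. Let $\rho$ be a high power of $\varpi$, and define automorphisms of $L$ and $V_0$ by
\begin{align*}
\alpha(v,g,u)&:=(\rho\,\theta v,\ \theta g,\ \theta u),\\
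\alpha(P,b,w_1,w_2)&:=(\rho^{-1}\sigma(D)PD^{-1},\ \rho^{-1}Db,\ \rho^{-1}\theta w_1,\ \rho^{-2}\theta w_2),
\end{align*}
where $Db:=(D_1b_{14},D_2b_{24})$. Then $\alpha(\gamma w)=\alpha(\gamma)\alpha(w)$. Moreover $\alpha$ is contractive on $L$, and $\alpha^{-1}$ is contractive on $V_0$ if $\rho$ is small enough.

For $\lambda=\sum_n\lambda_nt^n\in k$, the series
\[c_\lambda(\gamma):=\sum_n\lambda_n\,\alpha^{-n}\big(c(\alpha^n\gamma)\big)\]
converges, locally uniformly in $(\lambda,\gamma)$. It is a cocycle in $\gamma$ and is additive in $\lambda$. So $L$ acts by automorphisms on the additive group $V:=V_0\oplus k$ via
\[\gamma(w,\lambda):=(\gamma w+c_\lambda(\gamma),\lambda).\]
Put $\alpha(w,\lambda):=(\alpha w,t^{-1}\lambda)$. This is compatible with the action, since $\alpha(c_\lambda(\gamma))=c_{t^{-1}\lambda}(\alpha\gamma)$. As $\alpha^{-1}$ is contractive on $V$, the map $\chi\mapsto\chi\circ\alpha^{-1}$ is contractive on $\widehat V$. Therefore
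\[N:=\widehat V\rtimes L\]
is a contraction group of $p$-power exponent. It is nilpotent by (C5), and $C^*(N)\cong C_0(V)\rtimes L$.

\subsection{Orbits and stabilisers}
The coordinate $\lambda$ is $L$-invariant. We treat in turn the cases where it is zero, where it has at least two terms, and where it is a monomial.

\begin{lem}\label{lem:zero}
For the linear action on $V_0$, the algebra $C_0(V_0)\rtimes L$ is type I.
\end{lem}
\begin{proof}
Write $V_0=\fa\oplus W$, separating off the first summand. The algebra is then $C_0(\fa)\rtimes(\widehat W\rtimes L)$, with $\widehat W$ acting trivially on $\fa$. The action of $L$ on $W$ is algebraic over $K$, and $\widehat W$ may be identified with the $K$-linear dual of $W$. So $\widehat W\rtimes L$ is the group of points of a unipotent $K$-group. By Proposition \ref{prop:mackey}(ii), it suffices to show that, for each $P\in\fa$, the orbit $LP$ is closed and $\widehat W\rtimes L_P$ is CCR.

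If $P$ is supported on the entries $14,15,64,75$, then it is fixed and Theorem \ref{thm:B} applies. Suppose that it is not, and put $P':=\sigma(g)Pu^{-1}$. We claim that $h$ is bounded when $P'$ is bounded. Each arrow lies on one of the five paths $i\to j\to l$ of length two, and
\[P'_{il}-P_{il}=\sigma(g_{ij})P_{jl}-P_{ij}g_{jl}.\]
Here $g_{ij}$ and $g_{jl}$ are different powers of $h$. This proves the claim unless $P$ vanishes on all arrows. In that case it follows in the same way from $P'_{1l}-P_{1l}=\sigma(h^Q)P_{2l}-P_{13}g_{3l}$, for $l=4,5$.

The normal subgroup $L^0:=\{h=0\}$ moves $P$ by the translations
\[\sum_{l=4,5}\big(\sigma(g_{13})P_{3l}-P_{12}u_{2l}\big)e_{1l}.\]
As $u_{24}$ and $u_{25}$ range freely over $k$, the orbit $L^0P$ is closed. Together with the claim, this shows that $LP$ is closed and that $L_P/L^0_P$ is compact.

If $P_{12}=0$, then $L^0_P$ is either $L^0$ or its subgroup $\{g_{13}=0\}$. If $P_{12}\ne0$, then replacing $u_{24}$ and $u_{25}$ by zero is an isomorphism of $L^0_P$ onto $\{h=u_{24}=u_{25}=0\}$, and it does not affect the action on $W$. In each case $\widehat W\rtimes L^0_P$ is CCR by Theorem \ref{thm:B}. Hence so is $\widehat W\rtimes L_P$, by Lemma \ref{lem:cocompact}.
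\end{proof}

\begin{lem}\label{lem:nonmonomial}
If $\lambda$ has at least two non-zero coefficients, then the orbit map of every point $(w,\lambda)\in V$ is proper.
\end{lem}
\begin{proof}
Let $s_i:=\lambda(\rho^i)$ be the result of substituting $\rho^i$ for $t$, and put $\Delta:=s_1s_3-s_2^2$. If $\lambda=at^n(1+bt^r+\cdots)$ with $ab\ne0$, then $\Delta=a^2\rho^{4n}(b\rho^r+\cdots)\ne0$. The last two coordinates of $V_0$ transform by
\[w_i\mapsto gw_i+s_{i+1}v+s_i(g-1)\qquad(i=1,2).\]
So the invertible element $\Delta+s_3w_1-s_2w_2$ of $k\oplus\fa$ is multiplied on the left by $g$. Hence $g$, and then $v$, are bounded if $(v,g,u)(w,\lambda)$ is bounded.

It remains to consider the elements $(0,1,1+\kappa)$ with $\kappa\in J$. They act on the first coordinate by $P\mapsto P-(\Lambda+P)\kappa$, where $\Lambda$ is the diagonal matrix with the non-zero entries $\lambda(\rho D_i/\sigma(D_i))$. This is a proper function of $\kappa$.
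\end{proof}

\begin{lem}\label{lem:monomial}
For the action \eqref{eq:affine} on $X$, all orbits are locally closed and all stabilisers are CCR. The orbit of $(1,1,0,0)$ is not closed.
\end{lem}
\begin{proof}
Let $y=(P,R,w_1,w_2)\in X$. Its stabiliser contains the closed abelian subgroup
\[A_y:=\{(1-g,\ g,\ P^{-1}\sigma(g)P):g\in H\cap(1+J_0)\}.\]
We claim that every sequence $\gamma_n=(v_n,g_n,u_n)$ with $\gamma_n\cdot y\to y$ is bounded in $L/A_y$. It then follows that $L_y/A_y$ is compact, so $L_y$ is CCR by Lemma \ref{lem:cocompact}. It also follows that $L/L_y\to L\cdot y$ is a homeomorphism, so the orbit is locally compact and hence locally closed.

The matrix $S:=\bar PR^{-1}$ satisfies $\sigma(\bar g_n)S\bar g_n^{-1}\to S$. Suppose that $|h_n|\to\infty$ along a subsequence. Dropping the index $n$, the entries $13$ and $64$ of $\sigma(g)Pu^{-1}\to P$ give
\[\delta g_{13}+\sigma(h)^QP_{23}=O(|h|),\qquad(\delta g_{13})^p+\sigma(h)^{pQ}P_{34}=O(|h|^p).\]
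Comparing the second relation with the $p$-th power of the first gives $P_{34}=P_{23}^p$. In the same way, the entry $75$ gives $P_{35}=P_{23}^{pq}$. So $S_{34}=S_{23}^*$, and this contradicts Proposition \ref{prop:nonrecurrent}.

Thus $h_n$ is bounded. Applying Lemma \ref{lem:delta}(ii) to the entries $13$, $24$ and then $14$ shows that $\bar g_n$ is bounded. After multiplying $\gamma_n$ on the right by an element of $A_y$, we may assume that the entries $15$ and $25$ of $g_n$ vanish. Then $g_n$ is bounded, and by \eqref{eq:affine} so are $u_n$ and $v_n$. This proves the claim.

Now let $y=(1,1,0,0)$. Lift the sequence of Lemma \ref{lem:notproper} to a sequence $g_n\in H$. Choose $u_n\in g_n+J_0$ such that the entries $15$ and $25$ of $P_n:=\sigma(g_n)u_n^{-1}$ vanish. Then $\gamma_n:=(1-g_n,g_n,u_n)$ sends $y$ to $(P_n,1,0,0)$. The matrices $\bar P_n=\sigma(\bar g_n)\bar g_n^{-1}$ are bounded, and every non-zero entry of $P_n$ is a power of an entry of $\bar P_n$. So $\gamma_n\cdot y$ is bounded. However, $\gamma_n$ is unbounded in $L/L_y$, because $\bar g_n$ is unbounded and $L_y$ has compact image in $\bar H$. A closed orbit would be homeomorphic to $L/L_y$, so this orbit is not closed.
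\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The action of $L$ on the fibre $\lambda=1$ of $V$ is \eqref{eq:affine}. Powers of $\alpha$ and scalars in $\F_p^\times$ carry this fibre, with its orbits and stabilisers, to every other monomial fibre. By Lemmas \ref{lem:nonmonomial} and \ref{lem:monomial}, all orbits in $V\smallsetminus V_0$ are locally closed and have type I stabilisers. So the ideal $C_0(V\smallsetminus V_0)\rtimes L$ of $C^*(N)$ is type I by Proposition \ref{prop:mackey}(ii). The quotient by this ideal is type I by Lemma \ref{lem:zero}. Hence $N$ is type I.

By Lemma \ref{lem:monomial} some orbit is not closed, so $N$ is not CCR, and $\widehat N$ is not $T_1$. Since $N$ is type I, $\widehat N$ is homeomorphic to the primitive ideal space of $C^*(N)$.
\end{proof}

\end{document}
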